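\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathbb O}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\Pk}{P_+^{(k)}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{The $\widehat{\fsl}_n$ and $\widehat{\fsp}_n$ Spaces of Coinvariants\\
at Colliding Points}
\author{Claude}
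\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the coinvariants of integrable $\widehat{\fsl}_n$-modules with respect
to the currents that vanish at $s$ points of the line and annihilate a fixed
vector at $r$ further points. For every rank, level and highest weight, we prove
that the Verlinde rule gives their dimension however the points collide. For
$n=2$ this was conjectured by Feigin, Kedem, Loktev, Miwa and Mukhin. The
statement also holds for $\widehat{\fsp}_n$ with $r=0$, and it fails at every
level for $E_7$ and $E_8$. The proof shows that the vertex algebra $L_k(\fsl_n)$
is classically free for all positive integers $k$.
\end{abstract}

\section{Introduction}

Let $\g$ be a complex simple Lie algebra, and let $L_{k,\lambda}$ be the
integrable $\widehat\g$-module of level $k$ whose top component is the irreducible
$\g$-module $V_\lambda$. We place it at infinity, so that it is generated from
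$V_\lambda$ by $\g[t]$. For a subalgebra $\fb\subset\g[t]$, the quotient
$L_{k,\lambda}/\fb L_{k,\lambda}$ is called a space of coinvariants.

Suppose that $\g$ is $\fsl_n$ or $\fsp_n$ ($n$ even), acting on $V=\C^n$, and fix
a nonzero vector $v\in V$. For $p=\prod_{i=1}^s(t-z_i)$ and
$q=\prod_{j=1}^r(t-w_j)$ put
\[
\fb(p,q)=\{x\in\g[t]\;;\ x\equiv0\bmod p,\quad xv\equiv0\bmod pq\}.
\]
We take $r=0$ in the symplectic case. If the $s+r$ points are distinct, then
$\fb(p,q)$ is defined by $x(z_i)=0$ and $x(w_j)v=0$, and the Verlinde rule
\cite{TUY} gives
\begin{equation}\label{main}
\sum_\lambda\dim\bigl(L_{k,\lambda}/\fb(p,q)L_{k,\lambda}\bigr)\,\pi_\lambda
=\Bigl(\sum_\mu\dim V_\mu\cdot\pi_\mu\Bigr)^{s}
\Bigl(\sum_{j=0}^k\pi_{j\omega_{n-1}}\Bigr)^{r}.
\end{equation}
Here $\{\pi_\lambda\}$ is the standard basis of the Verlinde algebra of level $k$.

Feigin, Kedem, Loktev, Miwa and Mukhin \cite{FKLMM1} conjectured for $\fsl_2$
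that the dimension stays the same when the points collide. Using monomial bases,
they proved this for $r=0$ and for $s=0$, $k=1$. The sequels
\cite{FKLMM2,FKLMM3} settle $s=0$ at all levels, and character formulas are given
in \cite{FJLM}. In higher rank, the case $s=2$, $r=0$, $\lambda=0$ compares Zhu's
algebra with the $C_2$-algebra. Gaberdiel and Gannon \cite{GG} studied this
question and found that equality fails for $E_8$ at level one. Equality was proved
for $\fsl_n$ by B.~Feigin, E.~Feigin and Littelmann \cite{FFL}, and for $\fsp_n$
by E.~Feigin and Littelmann \cite{FL}. We know of no other earlier case valid at
all levels in rank greater than one, and of none for $\fsl_2$ with $r,s>0$.

We obtain the following results.

1) Formula \eqref{main} holds at \emph{all} points $z_i,w_j$, for all $n$, $k$ and
$\lambda$ (Theorem~\ref{thm:main}). In particular, the conjecture of
\cite{FKLMM1} is true. It is essential that the same vector $v$ is used at all
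the points $w_j$ (Remark~\ref{rem:lines}).

2) The PBW-graded vacuum module of $\widehat{\fsl}_n$ is defined by the relations
$x(z)^{k+1}=0$, where $x$ runs over the minimal nilpotent orbit. In other words,
$L_k(\fsl_n)$ is classically free (Theorem~\ref{thm:pbw}). This is the type $A$
case of a conjecture of E.~Feigin \cite{F1}. It was known for $\fsl_2$ \cite{F1},
for $\fsl_n$ at level one by Kanade \cite{Kan}, and for $\fsp_n$ by Linshaw and
Song \cite{LS}. Song and Zeng \cite{SZ} showed that it is false for $E_8$ at
level one.

3) For $r=0$, formula \eqref{main} makes sense for every simple Lie algebra. At
colliding points it fails for $E_7$ and $E_8$, at every level
(Theorem~\ref{thm:E}).

We do not decide the types $B_l$ ($l\geq3$), $D_l$ ($l\geq4$), $G_2$, $F_4$ and
$E_6$, and we do not construct monomial bases.

Our method differs from that of the papers above, except for the first step. As
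in \cite{FFL}, the PBW filtration bounds the coinvariants from above by a
commutative algebra. Its dual is the space of polynomials on a vector space $W$
that have degree at most $k$ in certain directions. At distinct points, the dual
of the coinvariants contains the functions on $G^s\times V^r$ that have degree at
most $k$ on certain lines. We put $W$ and $G^s\times V^r$ into one family and show
that every polynomial of the first kind extends to a function of the second kind.

Some polynomials extend for an elementary reason, namely the minors of block
Hankel matrices. All the others are then extended by the Ohsawa--Takegoshi theorem
\cite{OT}. The iteration we use is adapted from P\u aun's version \cite{P} of Siu's
proof of the invariance of plurigenera \cite{Siu}. It needs a bound for the poles
of the volume form of $W$ in terms of the poles of the minors. We get this bound
by counting arcs, in the spirit of \cite{ELM}, and by passing to the diagonal
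terms of minors, as in \cite{St}.

Section 2 fixes the notation and reduces the problem to one inequality. Section 3
constructs the family and the minors, and Section 4 counts arcs. Section 5
contains the extension argument and the main theorems. The Appendix treats $E_7$
and $E_8$.

\section{Spaces of coinvariants}

\subsection{Preliminary definitions}

In this section $\g$ is any simple Lie algebra, with $r=0$ unless $\g=\fsl_n$. Let
$\theta$ be the highest root, $e$ and $f$ root vectors for $\pm\theta$, and
$\OO\subset\g$ the adjoint orbit of $e$. Fix $k\geq1$, and let $\Pk$ be the set of
dominant integral weights with $\langle\lambda,\theta^\vee\rangle\leq k$. We write
$x_j=x\otimes t^j$ and $x(z)=\sum_{j\geq0}x_jz^j$. The elements $x_j$ with $j<0$
annihilate $V_\lambda\subset L_{k,\lambda}$. Let $I\subset U(\g[t])$ be the span
of the coefficients of all the series $x(z)^{k+1}$, $x\in\OO$. We use three
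standard facts.
\begin{itemize}
\item[(a)] $L_{k,\lambda}$ is the quotient of $U(\g[t])\otimes_{U(\g)}V_\lambda$
by the submodule generated by $e_1^{k-l+1}v_\lambda$, where
$l=\langle\lambda,\theta^\vee\rangle$ and $v_\lambda$ is a highest vector
\cite{Kac}.
\item[(b)] For $x\in\OO$, the series $(\sum_{j\in\mathbb Z}x_jz^j)^{k+1}$ acts by
zero on $L_{k,\lambda}$ \cite{LL}. Hence $IV_\lambda=0$.
\item[(c)] The quotient of $U(\g)$ by the two-sided ideal generated by $e^{k+1}$
is $\bigoplus_{\lambda\in\Pk}\mathrm{End}\,V_\lambda$ \cite{FZ}.
\end{itemize}
To treat all weights at once, consider the $\g[t]$-module
$\LL=\bigoplus_{\lambda\in\Pk}L_{k,\lambda}\otimes V_\lambda^*$, where $\g[t]$
acts on the first factor.

\begin{lemma}\label{pres}
$\LL\cong U(\g[t])/U(\g[t])I$.
\end{lemma}

\begin{proof}
Let $M$ be the graded module on the right. By (b) and (c), the vector
$\sum_\lambda\mathrm{id}_{V_\lambda}$ generates $\LL$ and is annihilated by $I$.
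So $M$ maps onto $\LL$.

The space $I$ is stable under $\mathrm{ad}\,\g$. Therefore it annihilates the
degree zero part $M_0$, and $M_0=\bigoplus V_\lambda\otimes V_\lambda^*$ by (c).
Let $v_\lambda\in M_0$ be a highest vector. Since $e_0^{l+1}f_0^lv_\lambda=0$, the
coefficient of $z^{k-l+1}$ in $e(z)^{k+1}f_0^lv_\lambda$ is a nonzero multiple of
$e_1^{k-l+1}v_\lambda$. So this vector is zero, and by (a) $M$ is a quotient of
$\LL$. The graded components are finite-dimensional, which completes the proof.
\end{proof}

\subsection{The Verlinde rule and collision of points}

For a subalgebra $\fb\subset\g[t]$ we consider the element
\[
\chi(\fb)=\sum_{\lambda\in\Pk}\dim(L_{k,\lambda}/\fb L_{k,\lambda})\,\pi_\lambda
\]
of the Verlinde algebra. We compare such elements coefficientwise, and we put
$\|\sum a_\lambda\pi_\lambda\|=\sum a_\lambda\dim V_\lambda$. Thus
$\|\chi(\fb)\|=\dim\LL/\fb\LL$. Let $\fb^z$ be the image of $\fb$ under
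$t\mapsto t-z$. We use the Verlinde rule in the following form.

\begin{theorem}[{\cite[Propositions 2.1, 2.5 and Theorem 2.9]{FJKLM}}]\label{mult}
Let $\fb_i\subset\g[t]$ be finitely many graded subalgebras, each containing
$t^M\g[t]$ for some $M$. Their spaces of coinvariants are finite-dimensional, and
$\chi(\bigcap_i\fb_i^{z_i})=\prod_i\chi(\fb_i)$ for distinct points $z_i$.
\end{theorem}

Put $\chi_{s,r}=\chi(\fb(t^s,t^r))$ and $\chi^0_{s,r}=\chi_{1,0}^s\chi_{0,1}^r$.
Clearly $\chi_{1,0}=\sum\dim V_\mu\cdot\pi_\mu$. For $\fsl_n$, the coefficient of
$\pi_\mu$ in $\chi_{0,1}$ is the dimension of the coinvariants of $V_\mu$ under
the stabilizer of $v$. This is the multiplicity of $V_\mu$ in
$\C[V]=\bigoplus_j\Sym^jV^*$. Hence $\chi^0_{s,r}$ is the right hand side of
\eqref{main}.

\begin{lemma}\label{red}
We have $\chi^0_{s,r}\leq\chi_{s,r}$. If equality holds for $(s+s',r+r')$ with
$s',r'\geq0$, then it holds for $(s,r)$.
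\end{lemma}

\begin{proof}
Every homogeneous element of $\fb(t^s,t^r)$ is the term of top degree of an
element of $\fb(p,q)$. Passing to terms of top degree in $L_{k,\lambda}$, we get
$\chi(\fb(p,q))\leq\chi_{s,r}$; this is the deformation argument of
\cite{FKLMM1}. Together with Theorem~\ref{mult}, it gives
$\chi^0_{s,r}\leq\chi_{s,r}$ and
$\chi_{s,r}\,\chi^0_{s',r'}\leq\chi_{s+s',r+r'}$. If equality holds for
$(s+s',r+r')$, then $(\chi_{s,r}-\chi^0_{s,r})\chi^0_{s',r'}\leq0$. Since
$\chi^0_{s',r'}\geq\pi_0$, the first factor is zero.
\end{proof}

\begin{remark}\label{rem:lines}
In \cite{FKLMM1} a separate line in $\C^2$ may be chosen at each point $w_j$. With
this freedom the dimension can jump. Take $s=0$, $r=3$ and three different lines,
annihilated by $x^{(1)},x^{(2)},x^{(3)}\in\fsl_2$. The subalgebra is spanned by
the elements $x^{(i)}\prod_{j\neq i}(t-w_j)$ and by $q\,\fsl_2[t]$. The $x^{(i)}$
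span $\fsl_2$, so the subalgebra tends to $t^2\fsl_2[t]$ as $w_j\to0$. For $k=1$
and $\lambda=0$ the dimension is $4$ at distinct points and $5$ in the limit.
\end{remark}

\section{The dual space and its deformation}

In Sections 3--5, $\g$ is $\fsl_n$ or $\fsp_n$, and $G$ is $SL_n$ or $Sp_n$. We
denote the matrix of the symplectic form by $J$. The orbit $\OO$ consists of the
matrices of rank one in $\g$, and they satisfy $x^2=0$. Put
\[
c=\dim\OO+2,\qquad\text{so that}\qquad c=2n\ \text{ for }\fsl_n,\qquad
c=n+2\ \text{ for }\fsp_n.
\]
We fix integers
\begin{equation}\label{range}
m\geq0\quad(m=0\text{ for }\fsp_n),\qquad r=nm,\qquad s\geq2r+3,\qquad N=s+m.
\end{equation}
By Lemma~\ref{red} it will be enough to consider these pairs $(s,r)$.

\subsection{A family of varieties}

Let $\mathbf e_1=v,\mathbf e_2,\dots,\mathbf e_n$ be a basis of $V$, and let
$E_{ab}$ be the matrix units. For $|\ve|<1$ put
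\begin{gather*}
p_\ve=t^s-\ve,\qquad q_\ve=t^r-\ve,\qquad S=\sum_{a<n}E_{a,a+1},\qquad
v(t)=\sum_at^{(a-1)m}\mathbf e_a,\\
Q_\ve=t^m-S-\ve E_{n1},\qquad P_\ve=p_\ve Q_\ve.
\end{gather*}
If $m=0$, we put instead $q_\ve=1$, $S=0$, $v(t)=v$ and $Q_\ve=1$. For $\ve\neq0$
the roots $z_i$ of $p_\ve$ and $w_j$ of $q_\ve$ are all distinct.

Let $\mathrm M=\Mat_n[t]$. We have $Q_\ve v(t)\equiv0\bmod q_\ve$ and
$\deg\det Q_\ve=r$. Comparing codimensions, we find
\[
\mathrm MP_\ve=\{x\in\mathrm M\;;\ x\equiv0\bmod p_\ve,\quad
xv(t)\equiv0\bmod p_\ve q_\ve\}.
\]
Put $\fa_\ve=\g[t]\cap\mathrm MP_\ve$. Then
\begin{equation}\label{chis}
\chi(\fa_\ve)=\chi^0_{s,r}\quad(\ve\neq0),\qquad\chi(\fa_0)=\chi_{s,r}.
\end{equation}
The first equality follows from Theorem~\ref{mult}. For the second, note that
$\fa_0$ is conjugate to $\fb(t^s,t^r)$ by the exponential of
$(v(t)-\mathbf e_1)\mathbf e_1^{\mathsf T}\in\g[t]$. This exponential acts on the
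finite-dimensional module $L_{k,\lambda}/t^{s+r}\g[t]L_{k,\lambda}$.

For $\xi\in\mathrm M/\mathrm MP_\ve$ we expand at infinity:
\[
\xi P_\ve^{-1}=(\text{a polynomial})+\sum_{j\geq0}\xi_jt^{-j-1}.
\]
Since $P_\ve$ is monic of degree $N$, the matrices $\xi_0,\dots,\xi_{N-1}$
identify $\mathrm M/\mathrm MP_\ve$ with $\widetilde W=\Mat_n^{\oplus N}$.
Multiplication by $t$ replaces $\xi_j$ by $\xi_{j+1}$. We use the same notation
for row vectors.

Let $X$ be the set of pairs $(\xi,\ve)$ such that $g=1+\ve\xi$ satisfies
\[
\ve^{-1}(\det g-1)\equiv0\bmod p_\ve\quad(\fsl_n),\qquad
\ve^{-1}(g^{\mathsf T}Jg-J)\equiv0\bmod p_\ve\quad(\fsp_n).
\]
These equations are polynomial in $\xi$ and $\ve$. For $\ve\neq0$, the map
$g\mapsto(g(z_i),\,g(w_j)v(w_j))$ identifies the fiber $X_\ve$ with
$G^s\times V^r$. The algebra $\g[t]$ acts on $X_\ve$ by left multiplication. The
point $g=1$ has an open orbit, and its stabilizer is $\fa_\ve$.

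The fiber $W=X_0$ is a linear subspace of $\widetilde W$. For $\fsp_n$ it is given
by $\xi_j\in\g$. For $\fsl_n$ we use $\xi/t^s=\xi P_0^{-1}(t^m-S)$, and find that
it is given by
\begin{equation}\label{trace}
\tr\eta_j=0\quad(0\leq j<s),\qquad\text{where}\quad\eta_j=\xi_{j+m}-\xi_jS.
\end{equation}
The natural injection $\g[t]/\fa_0\to W$ is an isomorphism, since both spaces have
dimension $s\dim\g+rn$.

Along every fiber, the scalar equations of $X$ have independent differentials in
$\xi$. (For $\fsp_n$ we keep only the entries above the diagonal.) Hence $X$ is a
Stein manifold, $\ve$ is a submersion, and the equations define a nowhere
vanishing relative volume form $\omega$, algebraic on each fiber. The fibers have
no nonconstant invertible regular functions. So $\omega$ is translation invariant
on $W$, and it is invariant under $G^s\times G^r$ on $X_\ve$ for $\ve\neq0$.

\subsection{Functional realization}

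If $u$ is not a root of $p_\ve q_\ve$, then $t-u$ acts invertibly on
$\mathrm M/\mathrm MP_\ve$.

\begin{definition}
Let $\ve\neq0$. A holomorphic function $F$ on $X_\ve$ has \emph{degree at most
$b$} if
\[
\tau\longmapsto F\Bigl(\bigl(1+\tfrac{\tau x}{t-u}\bigr)g\Bigr)
\]
is a polynomial of degree at most $b$ for all $x\in\OO$, all $g\in X_\ve$ and all
$u$ as above. A holomorphic function on $X$ has degree at most $b$ if this holds
on every fiber with $\ve\neq0$.
\end{definition}

The coordinates $\xi_j$ are affine functions of $\tau$. So every polynomial on $W$
extends to a function of finite degree on $X$.

Let $C\subset W$ be the closure of the set of classes of $x/(t-u)$ with $x\in\OO$
and $u\neq0$. Such a class is represented by $x(1-P_0(u)^{-1}P_0(t))/(t-u)$.
Therefore its coordinates are
\begin{equation}\label{cone}
\xi_j=-xP_0(u)^{-1}u^j\qquad(0\leq j<N).
\end{equation}
Let $\cP$ be the space of polynomials on $W$ that are annihilated by
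$\partial_\xi^{k+1}$ for all $\xi\in C$.

\begin{lemma}\label{dual}
{\rm(i)} $\cP$ is the graded dual of the quotient of $\Sym(W)$ by the ideal
generated by the symbols of the elements of $I$. Moreover,
$\|\chi_{s,r}\|\leq\dim\cP$.

{\rm(ii)} For $\ve\neq0$, the functions of degree at most $k$ on $X_\ve$ form a
space of dimension at most $\|\chi^0_{s,r}\|$.
\end{lemma}

\begin{proof}
Modulo $p_\ve q_\ve$, the series $x(z)$ converges for small $z$ to
$x/(1-zt)$. This is a multiple of $x/(t-u)$ with $u=1/z$.

(i) It follows that the symbols of $I$ span the same subspace of $\Sym^{k+1}W$ as
the powers $\xi^{k+1}$, $\xi\in C$. This is the first assertion. By
Lemma~\ref{pres}, the associated graded space of $\LL/\fa_0\LL$ for the PBW
filtration is a quotient of that algebra. Now use \eqref{chis}.

(ii) Let $U(\g[t])$ act on functions by differential operators. If $F$ has degree
at most $k$, then $IF=0$. The functional $a\mapsto(aF)(1)$ on $U(\g[t])$ vanishes
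on $\fa_\ve U(\g[t])+U(\g[t])I$, so it lies in $(\LL/\fa_\ve\LL)^*$. It determines
$F$, because the orbit of $1$ is open and $X_\ve$ is connected. Use \eqref{chis}
again.
\end{proof}

\subsection{Hankel minors}

For $\xi\in\widetilde W$ and $1\leq d\leq N$ consider the block Hankel matrix
\[
H_d(\xi)=(\xi_{i+j})_{0\leq i<d,\ 0\leq j\leq N-d}.
\]
By a \emph{Hankel minor} we mean a minor of one of these matrices, including the
empty minor $1$.

\begin{lemma}\label{rankone}
If $\xi\in W$ and all the matrices $H_d(\xi)$ have rank at most one, then
$\xi\in C$.
\end{lemma}

\begin{proof}
Let $\xi\neq0$. From $H_1$ and $H_N$ we get $\xi_j=\nu_j\,a\phi$, where $a$ is a
column, $\phi$ is a row and the $\nu_j$ are scalars. From $H_2$ we get
$(\nu_j)=(1:u:\dots:u^{N-1})$ with $u\in\mathbb P^1$. For $\fsp_n$ the assertion
now follows from \eqref{cone}.

For $\fsl_n$, the equations \eqref{trace} become $\phi\,Q_0(u)\,a=0$, homogenized
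in $u$. The matrix $Q_0(u)$ is nonzero for every $u\in\mathbb P^1$. So this
hypersurface in $\mathbb P^{n-1}\times\mathbb P^{n-1}\times\mathbb P^1$ contains
no fiber over $\mathbb P^1$, and it is the closure of its part over
$u\neq0,\infty$. On that part $x=a\phi P_0(u)$ lies in $\OO$, and \eqref{cone}
applies.
\end{proof}

\begin{lemma}\label{minors}
There are finitely many functions $\Delta_i$ on $X$, of degree at most one, whose
restrictions to $W$ span the same space as the Hankel minors.
\end{lemma}

\begin{proof}
Fix $d$. On row vectors $\phi\in\C^n[t]$ of degree less than $d$ consider the
linear map
\[
M(g):\ \phi\longmapsto\bigl((\phi g)_0,\dots,(\phi g)_{N-1},\
\text{the coefficient of $t^{d-1}$ in $\phi$}\bigr).
\]
We claim that its maximal minors have degree at most one on $X_\ve$. Put
$T\phi=\frac{\phi(t)-\phi(u)}{t-u}\,x$. Then
\[
\phi\,\bigl(1+\tfrac{\tau x}{t-u}\bigr)g
=(\phi+\tau T\phi)\,g+\tau\,\phi(u)x\,(t-u)^{-1}g.
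\]
We have $T^2=0$ and $(T\phi)(u)x=0$, and $T\phi$ has no term $t^{d-1}$. So after
the unimodular substitution $\phi\mapsto\phi-\tau T\phi$, the map becomes $M(g)$
plus $\tau$ times a map of rank at most one. This proves the claim.

The $i$-th block row of $M(g)$ is $(g_i,\dots,g_{i+N-1},\delta_{i,d-1})$. Here
$g_j=\ve\xi_j$ for $j<N-1$, and $g_{N-1}=1+\ve\xi_{N-1}$. Subtract the last block
column from the column $(g_{i+N-d})_i$. The matrix becomes
$(\ve H_d(\xi)\mid B_d)$, where the square matrix $B_d$ is polynomial in $\xi$ and
$\ve$. At $\ve=0$ it is constant and invertible, being block unitriangular after
a permutation of the block columns.

For the $\Delta_i$ take the maximal minors of $(H_d(\xi)\mid B_d)$, for all $d$.
By the claim they have degree at most one. At $\ve=0$ they span the space of all
minors of the matrices $H_d(\xi)$.
\end{proof}

\section{Poles of the Hankel minors}

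Let $\cO=\C[[y]]$ and $K=\C((y))$. For a matrix over $K$, consider the largest
pole order of its minors, the empty one included. By the Smith normal form, this
is the dimension of the $\cO$-module spanned by its columns modulo regular
vectors. So it depends only on the polar part of the matrix, and it is unchanged
by row and column operations over $\cO$.

For $\xi\in\widetilde W\otimes K/\cO$, let $\ell(\xi)$ be the largest pole order
of a Hankel minor of $\xi$. For $\mu\geq1$ put
\[
\widetilde Z_\mu=\{\xi\in\widetilde W\otimes K/\cO\;;\ \ell(\xi)\leq\mu\},\qquad
Z_\mu=\widetilde Z_\mu\cap(W\otimes K/\cO).
\]
These are closed subvarieties of $\widetilde W\otimes y^{-\mu}\cO/\cO$. The aim of
this section is the following estimate.

\begin{proposition}\label{arcs}
We have $\dim Z_1\leq c-1$, and $\dim Z_\mu\leq c\mu-2$ for $\mu\geq2$.
\end{proposition}

\subsection{Diagonal monomials}

\begin{lemma}\label{diag}
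For any $n\geq1$ we have $\dim\widetilde Z_\mu\leq2n\mu$. For $\fsp_n$ we have
$\dim Z_\mu\leq(n+1)\mu$.
\end{lemma}

\begin{proof}
For $i,j\in\mathbb Z$ and $1\leq a,b\leq n$ with $0\leq i+j<N$, place the entry
$(\xi_{i+j})_{ab}$ at the position $(\rho,\sigma)=(ni+a,\,nj+b)$. The array is
invariant under the shift by $(n,-n)$. Hence every coordinate occurs on one of the
$2n$ diagonals $\rho-\sigma=\delta$ with $-n<\delta\leq n$. Along a diagonal, $i$
and $j$ are nondecreasing. So after a shift its entries form the main diagonal of
a square submatrix of some $H_d$.

Give all Laurent coefficients of the entry at $(\rho,\sigma)$ the weight
$(\rho+\sigma)^2$. This is invariant under the shift. By the rearrangement
inequality, the diagonal term of any minor has larger weight than its other terms.
The ideal of $\widetilde Z_\mu$ contains the coefficients of $y^{-\mu-1}$,
$y^{-\mu-2},\dots$ in the Hankel minors. So its initial ideal contains the same
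coefficients of their diagonal terms.

Passing to the initial ideal preserves dimension. At a zero of the initial ideal,
consider the principal minor formed by the nonzero entries of one diagonal. We see
that the pole orders of these entries add up to at most $\mu$. Therefore the zero
set lies in a finite union of coordinate subspaces of dimension at most $2n\mu$.

For $\fsp_n$ replace $\xi_j$ by the symmetric matrix $J\xi_j$. The array is then
symmetric, and the $n+1$ diagonals with $0\leq\delta\leq n$ suffice.
\end{proof}

This proves Proposition~\ref{arcs} for $\fsp_n$, where $n+1=c-1$.

\subsection{The trace conditions}

Now let $\g=\fsl_n$. Since $c=2n$, we must show that the equations \eqref{trace}
lower the bound of Lemma~\ref{diag} by one, and by two if $\mu\geq2$.

Regard each entry of $\xi$ as the functional $u^j\mapsto(\xi_j)_{ab}$ on
polynomials in $u$ of degree less than $N$. Let $O(u_0,d)$ be the space of
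$K/\cO$-valued functionals that vanish on all multiples of $(u-u_0)^d$. Such
spaces at distinct points are linearly independent as long as the sum of the
numbers $d$ is at most $N$.

Three connected groups act on $\widetilde Z_\mu$: the group $GL_n(\cO/y^\mu)$ by
left multiplication, $GL_n(\C)$ by right multiplication, and $\C$ by translations
of $u$. Indeed, they act on each $H_d$ by row and column operations. Therefore
they preserve each irreducible component $Z$ of $\widetilde Z_\mu$. Fix such a
component $Z\neq\{0\}$.

Let $\gamma(\xi)$ be the rank of the $\C$-linear map
\[
\Mat_n(\cO)\to(K/\cO)^s,\qquad h\mapsto(\tr h\eta_j)_{0\leq j<s}.
\]
Its image is the $\cO$-module spanned by the $n^2$ vectors $((\eta_j)_{ab})_j$.
The set $Z^{(i)}=\{\xi\in Z;\ \gamma(\xi)=i\}$ is stable under left
multiplication. Consider the pairs $(h,\xi)\in GL_n(\cO/y^\mu)\times Z^{(i)}$ with
$h\xi\in Z_\mu$. For a given $\xi$, the admissible $h$ lie in a linear subspace of
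codimension $i$. Hence
\begin{equation}\label{cut}
\dim(Z^{(i)}\cap Z_\mu)\leq\dim Z^{(i)}-i.
\end{equation}

\begin{lemma}\label{zero}
$\dim Z^{(0)}\leq\max(\dim Z-2,\,0)$.
\end{lemma}

\begin{proof}
The set $Z^{(0)}$ is given by $\xi_{j+m}=\xi_jS$ for $0\leq j<s$. If $m=0$, this
means $\xi=0$. Let $m\geq1$. Since $S^n=0$, we have $Z^{(0)}\subset Z'$, where
$Z'\subset Z$ is given by $\xi_j=0$ for all $j\geq r$. Equivalently, all entries
lie in $O(0,r)$. As $O(0,r)\cap O(1,r)=0$ and $Z$ is stable under translations,
$Z'\neq Z$.

It remains to see that no nonzero component of $Z'$ lies in $Z^{(0)}$. Such a
component is stable under right multiplication. So its points would satisfy
$\xi_{j+m}h=\xi_jhS$ for all matrices $h$, and hence $\xi_j(Sh-hS)=0$ for $j<s$.
For $h=E_{a1}$ we have $(Sh-hS)\mathbf e_2=-\mathbf e_a$. Thus $\xi_j=0$ for
$j<s$, and so $\xi=0$.
\end{proof}

\begin{lemma}\label{one}
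If $\mu\geq2$ and $\gamma\leq1$ on $Z$, then $\dim Z\leq2n\mu-1$.
\end{lemma}

\begin{proof}
Let $\xi\in Z$ and $h=\mathrm{diag}(\beta,\beta^2,\dots,\beta^n)$. Then
$\eta_j(\xi h)h^{-1}=\xi_{j+m}-\beta^{-1}\xi_jS$. Let $\mathcal E$ be the
$\cO$-module of functionals spanned by the entries of $\xi$. Letting
$\beta\to\infty$, we see that the restriction of $\mathcal E$ to the multiples of
$u^m$ has dimension at most one. By translation, the same holds for $(u-u_0)^m$.

A plane in $\mathcal E$ would therefore meet every space $O(u_0,m)$ nontrivially.
This is impossible, because any three of these spaces are independent. So
$\dim\mathcal E\leq1$, that is, $\xi_j=\nu_jx/y$ with $x\in\Mat_n$ and
$\nu_j\in\C$.

Let $a$ be the rank of $x$, and let $b$ be the largest rank of a scalar Hankel
matrix $H_d(\nu)$. Then $\ell(\xi)=ab\leq\mu$. By Lemma~\ref{diag} with $n=1$,
such sequences $\nu$ depend on at most $2b$ parameters. Hence
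$\dim Z\leq2na-a^2+2b-1$ for some $a,b\geq1$ with $ab\leq\mu$. If $ab=1$, this
bound is $2n\leq2n\mu-1$. If $ab\geq2$, we use
\[
2nab-(2na-a^2+2b)=(2na-2)(b-1)+a^2-2\geq0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{arcs} for $\fsl_n$]
By \eqref{cut} and Lemma~\ref{zero}, $\dim(Z\cap Z_\mu)\leq\max(\dim Z-1,0)$.
Together with Lemma~\ref{diag} this settles $\mu=1$. Together with
Lemma~\ref{one} it settles the case where $\mu\geq2$ and $\gamma\leq1$ on $Z$. In
the remaining case $\{\gamma\leq1\}$ is a proper closed subset of $Z$, so
$\dim Z^{(1)}\leq\dim Z-1$. Then \eqref{cut} and Lemma~\ref{zero} give
$\dim(Z\cap Z_\mu)\leq\max(\dim Z-2,0)\leq2n\mu-2$.
\end{proof}

\section{Dimension of the coinvariants}

\subsection{Integrability and degree}

We use the following form of the theorem of Ohsawa and Takegoshi \cite{OT}. Let
$X$ be a Stein manifold with a holomorphic submersion $\ve$ to the unit disc, and
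let $\psi$ be a plurisubharmonic function on $X$. Let $\alpha$ be a holomorphic
top form on $X_0$ with $\int_{X_0}e^{-\psi}|\alpha|^2<\infty$. Then there is a
holomorphic top form $\tilde\alpha$ on $X$ that equals $\alpha\wedge d\ve$ along
$X_0$ and satisfies $\int_Xe^{-\psi}|\tilde\alpha|^2<\infty$.

\begin{lemma}\label{step}
Let $F_i$ be finitely many holomorphic functions on $X$ of degree at most $b$, not
all zero on $W$. For $\beta,\beta'>0$ put
$\Psi=(\sum|F_i|^2)^\beta(\sum|\Delta_i|^2)^{\beta'}$. If a polynomial $h$ on $W$
satisfies
\[
\int_W|h|^2\,\Psi^{-1}|\omega|^2<\infty,
\]
then $h$ extends to a holomorphic function on $X$ of degree less than
$\beta b+\beta'-c+1$.
\end{lemma}

\begin{proof}
Apply the quoted theorem with $\psi=\log\Psi$. We obtain an extension $F$ with
$\int_{X_\ve}|F|^2\Psi^{-1}|\omega|^2<\infty$ for almost all $\ve$. By continuity,
it suffices to bound the degree of $F$ on such a fiber. Put $b'=\beta b+\beta'$,
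and fix a triple $(x^0,u^0,g^0)$ as in Definition~1.

The map
\[
T_{x^0}\OO\oplus\C\to T_{g^0}X_\ve,\qquad
(x',a)\mapsto\Bigl(\frac{x'}{t-u^0}+\frac{a\,x^0}{(t-u^0)^2}\Bigr)g^0,
\]
is injective, as one sees by evaluating at $z_1$ and $z_2$. Choose a smooth
locally closed subvariety $\Sigma\subset X_\ve$ through $g^0$ whose tangent space
is complementary to the image. Choose also a smooth locally closed hypersurface
$\Sigma'\subset\OO$ through $x^0$, transversal to $\C x^0$. It has dimension
$c-3$. Consider the algebraic map
\[
\Phi(\tau,x,u,g)=\Gamma g,\qquad\Gamma=1+\frac{\tau x}{t-u},\qquad
x\in\Sigma',\ g\in\Sigma.
\]
For $x'=[a,x]\in T_x\OO$ we have $xx'=xax=\tr(ax)\,x$. So $x\,dx=\vartheta x$ for
a one-form $\vartheta$, and
\[
\Gamma^{-1}d\Gamma=\frac{x\,d\tau+\tau\,dx}{t-u}
+\frac{x\,(\tau\,du-\tau^2\vartheta)}{(t-u)^2}.
\]
The form $\omega$ is invariant under $\Gamma$, and the term with $\vartheta$ does
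not contribute to the determinant. Hence
$\Phi^*\omega=\tau^{c-2}d\tau\wedge\omega'$, where $\omega'$ is a volume form in
$(x,u,g)$ that does not depend on $\tau$ and is nonzero at $(x^0,u^0,g^0)$.

Take a small neighborhood $\Omega$ of this point. On
$\{|\tau|>1\}\times\Omega$ the map $\Phi$ is \'etale and, being algebraic, has
fibers of bounded size. On the same set
$\Psi\circ\Phi\leq\mathrm{const}\cdot|\tau|^{2b'}$. Therefore
\[
\int_{\{|\tau|>1\}\times\Omega}|F\circ\Phi|^2\,|\tau|^{2(c-2-b')}
\,|d\tau\wedge\omega'|^2<\infty.
\]
Expand the entire function $F\circ\Phi$ in powers of $\tau$. The powers are
orthogonal on circles. So the coefficient of $\tau^j$ vanishes on $\Omega$
whenever $j+c-2-b'\geq-1$. This is the required bound at the arbitrary point
$(x^0,u^0,g^0)$.
\end{proof}

\subsection{Extension of polynomials}

By resolution of singularities, there is a smooth projective variety $Y$ over
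$\mathbb P(W\oplus\C)$, isomorphic to it over $W$, with the following properties.
The boundary $Y\setminus W$ is a divisor with simple normal crossings, and the
Hankel minors define a morphism from $Y$ to a projective space.

For a boundary component $E$, let $\mu(E)$ be the largest pole order of a Hankel
minor along $E$, and let $\kappa(E)$ be the pole order of $\omega$. We have
$\mu(E)\geq1$, because the coordinates are minors. Put
\[
D=\sum_E\mu(E)E,\qquad R=\sum_E\kappa(E)E,\qquad B=\sum_{\mu(E)\geq2}E.
\]
The restrictions of the $\Delta_i$ to $W$ generate the sheaf $\cO_Y(D)$.

\begin{lemma}\label{boundary}
{\rm(i)} $R+B\leq cD$.

{\rm(ii)} Every $f\in\cP$ lies in $H^0(Y,kD+MB)$ for some integer $M\geq1$.
\end{lemma}

\begin{proof}
Take local coordinates $y_1,y_2,\dots$ at a general point of $E=\{y_1=0\}$.
Consider the arcs $y_1=y\,a_1(y)$, $y_i=a_i(y)$ $(i\geq2)$, with $a_i\in\cO$ and
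with $a(0)$ close to $(1,0,\dots,0)$. Along such an arc, the polar part of $\xi$
lies in $Z_{\mu(E)}$.

(i) This polar part depends holomorphically on finitely many coefficients of $a$.
At $a=(1,0,\dots,0)$, the image of the differential is the $\cO$-module spanned by
the polar parts of $y_1\partial_1\xi,\ \partial_2\xi,\ \partial_3\xi,\dots$ The
determinant of these vectors has pole order $\kappa(E)-1$, so the module has
dimension at least $\kappa(E)-1$. Thus $\kappa(E)\leq\dim Z_{\mu(E)}+1$, and
Proposition~\ref{arcs} gives (i).

(ii) Let $\mu(E)=1$. Along each arc $\xi=\xi'/y+\xi''(y)$ with $\xi''$ regular,
and $\xi'\in C$ by Lemma~\ref{rankone}. Since $\partial_{\xi'}^{k+1}f=0$, Taylor's
formula shows that $f$ has a pole of order at most $k$ along $E$. The remaining
poles are absorbed by $MB$.
\end{proof}

\begin{proposition}\label{extend}
Every $f\in\cP$ extends to a holomorphic function on $X$ of degree at most $k$.
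\end{proposition}

\begin{proof}
Let $f\neq0$, and take $M$ as in Lemma~\ref{boundary}. The boundary components
generate $\mathrm{Pic}\,Y$. So we can choose a divisor $A$ supported on the
boundary such that $A+iB$ is globally generated for $0\leq i\leq M$. Let
$\Lambda_i=H^0(Y,A+iB)$, a finite-dimensional space of polynomials on $W$.

Call a space of polynomials \emph{$b$-extendable} if its elements extend to
holomorphic functions on $X$ of degree at most $b$. The space $\Lambda_0$ is
$b_0$-extendable for some integer $b_0$. We apply Lemma~\ref{step} in three ways.
Each time, the $F_i$ are extensions of a basis of the space assumed to be
extendable. The integrand is locally bounded on $W$, because the spaces
$\Lambda_i$ have no base points. Suppose that at the boundary it grows no faster
than $\prod|y_E|^{-2a_E}$, where $y_E$ is a local equation of $E$. Then we say
that its poles are bounded by $\sum a_EE$. It is integrable if all $a_E<1$.

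1. Suppose that $f^j\Lambda_i$ is $b$-extendable and $i<M$. Take
$h\in f^j\Lambda_{i+1}$, $\beta=1$ and $\beta'=c$. The poles of the integrand are
bounded by $B-cD+R\leq0$. So $f^j\Lambda_{i+1}$ is $b$-extendable.

2. Suppose that $f^j\Lambda_M$ is $b$-extendable. Take $h\in f^{j+1}\Lambda_0$,
$\beta=1$ and $\beta'=c+k$. The poles are bounded by
\[
(kD+MB)+A-(A+MB)-(c+k)D+R=R-cD\leq0.
\]
So $f^{j+1}\Lambda_0$ is $(b+k)$-extendable. By steps 1 and 2 and induction,
$f^j\Lambda_0$ is $(b_0+jk)$-extendable for every $j$.

3. Use the space $f^j\Lambda_0$, and take $h=f$, $\beta=1/j$ and
$\beta'=c-\delta$ with $\delta>0$. The factor $|f|^2$ cancels, and the poles are
bounded by
\[
-A/j-(c-\delta)D+R\leq\delta D-A/j.
\]
Fix a small $\delta$, and then $j\geq b_0/\delta$ so large that all coefficients
on the right are less than one. Then $f$ has an extension of degree less than
$k+b_0/j-\delta+1\leq k+1$.
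\end{proof}

\subsection{The main theorems}

\begin{theorem}\label{thm:main}
Let $\g=\fsl_n$, or let $\g=\fsp_n$ and $r=0$. For every $k\geq1$, formula
\eqref{main} holds for all $z_1,\dots,z_s,w_1,\dots,w_r\in\C$, not necessarily
distinct. For each $\lambda$, the spaces of coinvariants form a vector bundle over
$\C^s\times\C^r$.
\end{theorem}

\begin{proof}
Suppose first that $(s,r)$ is as in \eqref{range}. Take finitely many linearly
independent elements of $\cP$, and extend them by Proposition~\ref{extend}. The
extensions remain independent on $X_\ve$ for small $\ve\neq0$. Hence
Lemmas~\ref{red} and~\ref{dual} give
\begin{equation}\label{chain}
\|\chi^0_{s,r}\|\leq\|\chi_{s,r}\|\leq\dim\cP\leq\|\chi^0_{s,r}\|.
\end{equation}
Since $\chi^0_{s,r}\leq\chi_{s,r}$ coefficientwise, the two elements are equal. By
Lemma~\ref{red} they are equal for all $s$ and $r$ under consideration.

In general, $\fb(p,q)$ is the intersection of the subalgebras
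$\fb(t^{s_z},t^{r_z})^z$, where $s_z$ and $r_z$ are the multiplicities of $z$ as a
root of $p$ and of $q$. So Theorem~\ref{mult} gives \eqref{main}.

The spaces of coinvariants are the fibers of the $\C[z,w]$-module
$L_{k,\lambda}[z,w]/\fb(p,q)L_{k,\lambda}[z,w]$. We have
$\fb(p,q)\supset pq\,\g[t]$. By induction on the degree, the module is therefore
generated by any finite set of homogeneous vectors that spans
$L_{k,\lambda}/t^{s+r}\g[t]L_{k,\lambda}$. Its fibers have constant dimension, so
it is locally free.
\end{proof}

Let $\mathcal R$ be the quotient of $\Sym(t\g[t])$ by the ideal generated by the
coefficients of the series $(\sum_{j\geq1}x_jz^j)^{k+1}$, $x\in\OO$. This is the
arc algebra of the $C_2$-algebra of $L_k(\g)=L_{k,0}$. It maps onto the PBW-graded
module $\mathrm{gr}\,L_{k,0}$, and classical freeness means that this map is
bijective; see \cite[Section 2]{Kan}.

\begin{theorem}\label{thm:pbw}
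For $\g=\fsl_n$ or $\fsp_n$ and every $k\geq1$, we have
$\mathcal R\cong\mathrm{gr}\,L_{k,0}$.
\end{theorem}

\begin{proof}
Take $m=0$ and $N=s\geq3$. By Lemma~\ref{dual}(i) and the shift
$x_j\mapsto x_{j+1}$, the space $\cP$ is dual to $\mathcal R/(t^{N+1}\g[t])$. By
\eqref{chain} its dimension is $\|\chi_{1,0}^N\|$. This is the coefficient of
$\pi_0$ in $\chi_{1,0}^{N+1}$, which equals
$\dim L_{k,0}/t^{N+1}\g[t]L_{k,0}$ by Theorem~\ref{thm:main}.

Both quotients are graded by the degree in $t$, and the first maps onto the
PBW-graded version of the second. So their dimensions agree in each degree. In
degrees at most $N$, the two quotients coincide with $\mathcal R$ and $L_{k,0}$
respectively. Since $N$ is arbitrary, the theorem follows.
\end{proof}

\section{Appendix}

\subsection{The types $E_7$ and $E_8$}

For $E_8$ with $k=1$ and $N=2$, the jump described below was found in \cite{GG}.

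\begin{theorem}\label{thm:E}
Let $\g$ be of type $E_7$ or $E_8$. For every $k\geq1$ and $N\geq3$ there is
$\lambda\in\Pk$ such that $\dim L_{k,\lambda}/t^N\g[t]L_{k,\lambda}$ is larger
than the Verlinde number for $N$ distinct points.
\end{theorem}

\begin{proof}
By Lemma~\ref{red} it suffices to find a jump for $N=2$ or $N=3$. We use
Bourbaki's numbering. Call a triple $(k,\lambda,\alpha)$ \emph{special} if
$\alpha$ is a weight of $L_{k,\lambda}/t^N\g[t]L_{k,\lambda}$. Call it
\emph{generic} if $\alpha$ is a weight of the coinvariants at $N$ distinct points.
The latter space is the direct sum of the modules
$V_{\mu_1}\otimes\dots\otimes V_{\mu_N}$, $\mu_i\in\Pk$, with multiplicity equal
to the coefficient of $\pi_\lambda$ in $\pi_{\mu_1}\cdots\pi_{\mu_N}$
\cite[Theorem 3.1]{F2}. The inequality of Lemma~\ref{red} holds for each weight
separately. So generic triples are special, and we need a special triple that is
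not generic. Let $\Pi$ be the polytope given by $(\mu,\beta)\leq1$ for all roots
$\beta$.

(i) \emph{Every integral weight $\alpha\in Nk\Pi$ is special for some $\lambda$.}
Indeed, $\alpha$ is the weight of an extremal vector in some $L_{k,\lambda}$. This
vector is annihilated by $\g\otimes t^{-j}$ for $j\geq N$, because
$(\alpha,\beta)+jk\geq0$ for all roots $\beta$. Pairing with it under the
contravariant form gives a nonzero functional on the coinvariants.

(ii) \emph{A sum of special triples is special.} A functional $\phi$ on the
coinvariants is determined by the function $g\mapsto\phi(gv_\lambda)$ on the
connected group $G(\C[t]/t^N)$. Restrict $\phi\otimes\phi'$ to
$L_{k+k',\lambda+\lambda'}\subset L_{k,\lambda}\otimes L_{k',\lambda'}$. The
result corresponds to the product of two nonzero functions, so it is nonzero.

(iii) Consider the segment $[\omega_2/2,\omega_7]$ for $E_7$ and
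$[\omega_1/2,\omega_2/3]$ for $E_8$. \emph{It is an edge of $\Pi$.} To see this,
remove the two corresponding nodes from the extended Dynkin diagram. What is left
is a chain that starts at the affine node and is adjacent to both removed nodes.
Subtracting the simple roots of the chain from $\theta$ one at a time, we get
$\mathrm{rank}\,\g-1$ independent roots that equal $1$ on the segment. Subtracting
also one of the two removed simple roots, we get the inequalities that cut out its
two ends.

This edge lies in the dominant chamber. So if a weight of $V_\mu$, $\mu\in\Pk$,
lies on the edge of $k\Pi$, it equals $\mu$. Hence, for a generic triple with
$\alpha$ on the edge of $Nk\Pi$, we have $\alpha=\sum\mu_i$, where the
$\mu_i\in\Pk$ lie on the edge of $k\Pi$ and
$V_\lambda\subset\bigotimes V_{\mu_i}$. Recall also that all $\g$-modules
$V_\mu$ are self-dual.

Let $\g=E_7$ and $N=2$. By (i), the triples $(1,\omega_7,\omega_2)$ and
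$(1,0,2\omega_7)$ are special. By (ii), so is
$(k,\omega_7,\omega_2+2(k-1)\omega_7)$. If it were generic, then
$\mu_1-\mu_2=\pm(\omega_2-2\omega_7)$ would be a weight of $V_{\omega_7}$. But its
squared length is $7/2$, and those weights have squared length $3/2$.

Let $\g=E_8$ and $N=2$. The triple $(1,0,\omega_1)$ is special by (i), and
$(3,0,2\omega_2)$ is generic. So $(k,0,k\omega_1)$ is special, and so is
$(k,0,(k-3)\omega_1+2\omega_2)$ for $k\geq3$. A generic triple on the edge with
$\lambda=0$ has $\alpha=2\mu_1$. This excludes the first triple for odd $k$, and
the second for even $k\geq4$.

Finally, for $E_8$ and $k=2$ take $N=3$. The weight $2\omega_2$ is special for
some $\lambda$ by (i). It is not generic, since $\omega_1$ is the only integral
weight on the edge of $2\Pi$.
\end{proof}

\end{document}
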